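\documentclass[10pt,reqno]{amsart}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbf A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\BC}{\mathcal{BC}}
\newcommand{\Fl}{\mathbf F_\ell}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\Spd}{\operatorname{Spd}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Sht}{\operatorname{Sht}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\sst}{\mathrm{ss}}

\begin{document}

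\title{Steinness of Local Shtuka Towers at Every Open Level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which members of a local Shimura tower are Stein when the level runs through all open subgroups, compact or not. Every compact level is Stein, as conjectured by Hansen and Scholze. The admissible period domain is Stein if and only if the Newton and Hodge points agree at every distinguished vertex of the Tits index of the group. The same classification holds over local function fields for arbitrary cocharacters. For moduli of shtukas with any number of fixed legs and arbitrary bounds, in either characteristic, every rigid space finite over a compact level is Stein. The positive results come from a descent theorem for Steinness along profinite torsors, and the negative ones from a Hartogs argument on charts of $\Bun_G$.
\end{abstract}

\maketitle
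\tableofcontents

\section{Introduction}

Hansen and Scholze conjectured that a local Shimura variety is a Stein space at every compact open level \cite[Conjecture~1.10]{HanSC}. At the time this was known for the Lubin--Tate and Drinfeld towers, for $\mu$-ordinary data, and for certain Hodge--Newton reducible data built from these. Yang \cite{Yan26} has since proved it for the basic towers with $G=\mathrm{GL}_n$, $\mu=(1,1,0^{n-2})$ and $n$ odd, which include Hansen's test case $n=5$. The functions in that proof come from an integral PEL Shimura variety, and its compactness estimate depends on the shape of $\mu$ and the parity of $n$.

The conjecture is part of a larger question. The tower continues through the noncompact open subgroups and ends at the period domain, which is Stein in the Drinfeld case and projective in the Lubin--Tate case. Moreover, local Shimura varieties are only the minuscule, one-legged, $p$-adic examples of moduli spaces of local shtukas. We find the exact range of Stein levels, and we remove these three restrictions at compact level.

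Let $E$ be a nonarchimedean local field of residue characteristic $p$, let $G/E$ be a connected reductive group, let $\mu$ be a conjugacy class of cocharacters, and let $b\in B(G,\mu)$. Suppose first that
\begin{equation}\label{eq:rigid}
\mu\text{ is minuscule}\qquad\text{or}\qquad E\text{ has characteristic }p.
\end{equation}
The modifications bounded by $\mu$ of the bundle $\cE_b$ on the Fargues--Fontaine curve then form a projective variety $\cF$ over the completed maximal unramified extension of the reflex field. The admissible locus $\cF^a$ is the analytic open subset where the modified bundle is trivial. We assume that it is nonempty. This is automatic for local Shimura data by \cite[Proposition~24.1.2]{SW20}, whose cocharacter is the inverse of ours. Trivializations form a $G(E)$-torsor $M_\infty\to\cF^a$, and for every open subgroup $H\subset G(E)$ we obtain a partially proper rigid space
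\[
M_H=M_\infty/H,\qquad M_{G(E)}=\cF^a .
\]
For compact $H$ these are the local Shimura varieties of \cite{SW20} and their function field analogues of \cite{HV}.

Let $\Delta$ be the set of Galois orbits of simple roots of $G$. For $\alpha\in\Delta$, let $\omega_\alpha$ be the sum of the corresponding fundamental weights, taken in the rational span of the roots. Using dominant representatives, put
\[
c_\alpha=\langle\omega_\alpha,\mu-\nu_b\rangle\ge0 .
\]
For $\mathrm{GL}_n$ these are the vertical distances between the Hodge and Newton polygons. Call $\alpha$ \emph{rational} if $G$ has a maximal parabolic subgroup of type $\alpha$ over $E$, that is, if $\alpha$ is distinguished in the Tits index.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:rigid}, and let $H\subset G(E)$ be any open subgroup. Then $M_H$ is Stein if and only if, for every rational $\alpha$ with $c_\alpha>0$, the group $H$ has bounded image in the $E$-simple factor of $G^{\ad}$ to which $\alpha$ belongs. In particular:
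\begin{enumerate}[label=\textup{(\roman*)}]
\item $M_H$ is Stein for every compact open $H$, so the Hansen--Scholze conjecture holds;
\item $\cF^a$ is Stein if and only if $c_\alpha=0$ for every rational $\alpha$.
\end{enumerate}
\end{theorem}

If $G$ is quasi-split, (ii) says that $\cF^a$ is Stein exactly when $b$ is $\mu$-ordinary. If $b$ is basic, $G^{\ad}$ is simple and $\mu$ is noncentral, then all $c_\alpha$ are positive, and $M_H$ is Stein exactly when $H$ is bounded modulo the centre. This applies to the towers of \cite{Yan26}. It also shows, for $0<k<n$, that the open subset of the Grassmannian $\operatorname{Gr}(k,n)$ on which the modification of $\cO^n$ is semistable is Stein if and only if $\gcd(k,n)=1$. For $k=1$ this subset is Drinfeld's space.

Now drop \eqref{eq:rigid}. Fix a complete algebraically closed extension $C$ of $\breve E$, distinct closed points $x_1,\dots,x_r$ of the Fargues--Fontaine curve $\cX$ of $C^\flat$, and arbitrary bounds $\mu_1,\dots,\mu_r$. For $b\in B(G)$, let $\Sht_\infty$ be the diamond over $\Spd C$ of trivializations of $\cE_b$ away from the $x_i$ which are meromorphic and bounded by $\mu_i$ at $x_i$; see \cite[Lecture~23]{SW20} and \cite[\S IX.3]{FS}. Put $\Sht_K=\Sht_\infty/K$. This need not be a rigid space, so we test it with rigid spaces.

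\begin{theorem}\label{thm:shtuka}
Let $E$, $G$, $b$ and $\mu_1,\dots,\mu_r$ be arbitrary, and let $K\subset G(E)$ be compact open. Let $X$ be a partially proper rigid space over $C$ with a quasi-compact morphism $X^\diamond\to\Sht_K$ over $\Spd C$ such that $|X|\to|\Sht_K|$ has finite fibres. Then $X$ is Stein.
\end{theorem}

In characteristic $p$ one may take for $X$ the whole space. For $p$-adic $E$ and nonminuscule $\mu$, examples come from smooth closed subvarieties $S$ of the flag variety, defined over a finite extension of $\breve E$, which satisfy Griffiths transversality. These lift to the $B_{\mathrm{dR}}^+$-Grassmannian \cite{HK}, so the space of $K$-level structures over the admissible part of $S$ is Stein. We do not classify the noncompact levels when \eqref{eq:rigid} fails or when there are several legs.

\smallskip\noindent\textit{Outline of the proof.}
As in \cite{SW13} and \cite{Yan26}, we view an infinite-level point as a tuple of sections of a vector bundle on $\cX$. We evaluate these sections at many points of $\cX$. This embeds $\Sht_\infty$ as a closed subspace of a product of affine lines over different untilts of $C^\flat$, and gives compact sublevel sets at once.

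The coordinates are not functions at any finite level, but their reductions are. They define formal models of the sublevel sets, carrying an ample line bundle which is trivial on the generic fibre. This construction is adapted from Scholze's use of the Hodge--Tate period map in \cite{Sch15}. Serre vanishing lifts the reductions to analytic functions, and Cartan's argument with analytic polyhedra, as used in \cite{MP21}, then gives a Stein exhaustion.

For period domains, the Hodge--Newton decomposition reduces us to a simple group with all $c_\alpha>0$. If the group is anisotropic, the period domain is itself a compact level. If it is isotropic, every nonbasic stratum in the relevant component of $\Bun_G$ has codimension at least two. We find an affine space in $\cF$ which meets the nonadmissible locus and inherits this codimension bound, using the charts of Fargues--Scholze \cite{FS}. Hartogs extension then rules out Steinness.

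\smallskip\noindent\textit{Organization.}
Section~\ref{sec:descent} proves the descent theorem, and Section~\ref{sec:infinite} deduces Theorem~\ref{thm:shtuka}. Section~\ref{sec:period} classifies the Stein period domains. Section~\ref{sec:levels} treats all open levels. Appendix~\ref{app:dim} contains the dimension estimate used in the Hartogs argument.

\section{Profinite covers and global functions}\label{sec:descent}

\subsection{Conventions and the descent theorem}
Rigid spaces are separated adic spaces locally of finite type over a nonarchimedean field. Compactness and $\Int$ refer to the Berkovich space of rank-one points. A partially proper rigid space has no boundary, and each of its Berkovich points has a basis of affinoid neighbourhoods. Such a space is \emph{Stein} if it is the union of affinoids $W_m\subset\Int(W_{m+1})$, each a Weierstrass domain in the next.

\begin{lemma}\label{lem:permanence}
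For partially proper rigid spaces the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Steinness is unaffected by extension of the ground field and by passage to the reduced subspace.
\item If $X'\to X$ is finite and $X$ is Stein, so is $X'$. The converse holds if the map is also surjective.
\item Finite products and countable disjoint unions of Stein spaces are Stein.
\item Under an affine morphism of algebraic varieties, the preimage of a Stein open subset is Stein.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (b) are \cite[Theorem~1.12 and Corollaries~1.14--1.17]{MP21}. For (c), use product and diagonal exhaustions. For (d), let $(U_m)$ be a Stein exhaustion of the open subset. The preimage of $U_{m+1}$ is closed in some $U_{m+1}\times\A^{n_m}$. Let $W_m$ be its intersection with the product of $U_m$ and a closed polydisc. If the radii grow fast enough, $(W_m)$ is a Stein exhaustion.
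\end{proof}

Let $k$ be the residue field of $C$. Absolute values on untilts are normalized by $|a^\sharp|=|a|$. On a diamond over $\Spd C=\Spd C^\flat$, a section $g$ of $\cO^\flat$ has an untilt $g^\sharp$ over $C$. A strict inequality between absolute values which holds at all rank-one points holds at all points.

\begin{theorem}\label{thm:descent}
Let $X$ be a partially proper rigid space over $C$, and let $\widetilde X\to X^\diamond$ be a torsor under a profinite group $\Gamma$. Let $C_1,\dots,C_n$ be untilts of $C^\flat$, and let
\[
f=(f_1,\dots,f_n):\widetilde X\longrightarrow(\A^1_{C_1})^\diamond\times_{\Spd C^\flat}\dots\times_{\Spd C^\flat}(\A^1_{C_n})^\diamond
\]
be a quasi-compact morphism over $\Spd C^\flat$. Suppose that every fibre of $|f|$ has finite image in $|X|$, and that the subsets $\{\max_j|f_j|\le R\}$, $R\in|C^\times|$, are $\Gamma$-stable. Then $X$ is Stein.
\end{theorem}

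The proof occupies the rest of this section. We may assume that $X$ is reduced. Choose $\varpi\in C^\flat$ with $\max_j|p|_{C_j}<|\varpi|^4<1$. The subset $\{\max_j|f_j|\le|\varpi|^{-m}\}$ is the preimage of a quasi-compact open subset $Y_m\subset X$. The $Y_m$ cover $X$. Since $\max_j|f_j|$ descends to a continuous function on the Berkovich space of $X$, we have $Y_m\subset\Int(Y_{m+1})$.

\subsection{Tilted coordinates}
Fix $m$, and put $Y=Y_{m+2}$ and $Y^+=Y_{m+3}$. Let $D\subset\A^n_{C^\flat}$ be the closed unit polydisc.

\begin{lemma}\label{lem:tilt}
There are a cofiltered limit $\widehat Y^+\to Y^+$ of surjective finite \'etale covers and a morphism $z=(z_1,\dots,z_n):\widehat Y^+\to(\A^n_{C^\flat})^\diamond$ with the following properties. The preimage of $Y$ is $\widehat Y:=z^{-1}(D)$, the preimage of $Y_m$ is $\{\max_j|z_j|\le|\varpi|^2\}$, and every fibre of $|z|$ has finite image in $|X|$.
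\end{lemma}

\begin{proof}
Write $\sharp_j$ for untilting over $C_j$, and put $u_j=(\varpi^{\sharp_j})^{m+4}f_j$. Over $Y^+$ we have $|u_j|\le|\varpi|$. Let $\widehat Y^+$ be the space of solutions $T_j\in\cO^\flat$ of
\[
(1+T_j)^{\sharp_j}=1+u_j\qquad(1\le j\le n)
\]
over the preimage of $Y^+$ in $\widetilde X$. Each equation defines a $\mathbf Z_p(1)$-torsor if $C_j$ has characteristic zero, and an isomorphism otherwise. Finite \'etale covers of a cofiltered limit of spatial diamonds descend to a finite stage \cite[Proposition~11.23]{Sch17}. Hence $\widehat Y^+$ is a limit of finite \'etale covers of $Y^+$.

Since $|T_j^{\sharp_j}-u_j|\le|p|_{C_j}<|\varpi|^4$, the conditions $|u_j|\le|\varpi|^i$ and $|T_j|\le|\varpi|^i$ are equivalent for $i\le4$. Take $z_j=\varpi^{-2}T_j$. The assertion about fibres holds because $f$ factors through $z$.
\end{proof}

We call the finite \'etale covers in this system, and their restrictions to open subsets of $Y^+$, \emph{stages}.

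\begin{lemma}\label{lem:approx}
Let $V\subset Y^+$ be an affinoid open with preimage $\widehat V$, let $g\in\cO^\flat(\widehat V)$, and let $\varepsilon\in|C^\times|$. There are a stage $V'\to V$, an integer $e\ge1$ and $a\in\cO(V')$ such that
\begin{equation}\label{eq:approx}
|a-(g^\sharp)^e|<\max(|g|,\varepsilon)^e\quad\text{on }\widehat V .
\end{equation}
Finitely many such data can be treated with a common stage and a common $e$.
\end{lemma}

\begin{proof}
By \cite[Lemma~15.3]{Sch17}, there is a cofiltered system of finite Galois \'etale covers $V_\beta\to V$ such that the uniform completion of $\varinjlim\cO(V_\beta)$ is perfectoid. The limit of the $V'\times_VV_\beta$, over all stages $V'$ and all $\beta$, is therefore affinoid perfectoid, and the functions from finite levels are dense on it. Choose $w\in\cO(V'\times_VV_\beta)$ with $|w-g^\sharp|<\varepsilon$.

Since $g$ is defined on $\widehat V$, all conjugates of $w$ under the Galois group of $V_\beta/V$ satisfy the same inequality. Their product $a$ lies in $\cO(V')$ and satisfies \eqref{eq:approx}, with $e$ the order of the group. Finally, \eqref{eq:approx} persists when $(a,e)$ is replaced by $(a^i,ie)$.
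\end{proof}

\subsection{Formal models and lifting}
Let $g_1,\dots,g_s$ be polynomials over $C^\flat$ without common zero on $D$. We regard them as functions on $\widehat Y^+$ through $z$, and put
\[
\psi=\max_j|g_j|,\qquad D_i=\{y\in D:|g_j(y)|\le|g_i(y)|\text{ for all }j\}.
\]
Call the family \emph{fine} if each $z^{-1}(D_i)$ lies over an affinoid open $V_i\subset Y^+$.

\begin{lemma}\label{lem:fine}
Fine families exist.
\end{lemma}

\begin{proof}
Let $y$ be a Berkovich point of $D$. The rank-one points of $z^{-1}(y)$ have finite image in $Y\subset\Int(Y^+)$. This image lies in the interior of an affinoid $V\subset Y^+$, namely a disjoint union of small neighbourhoods. The Berkovich points of $\widehat Y$ not lying over $\Int(V)$ form a compact set whose image in $D$ misses $y$. Thus $y$ has an affinoid neighbourhood in $D$ whose preimage lies over $V$.

Finitely many such neighbourhoods cover $D$. This covering is refined by a rational covering $(D_i)$, generated by functions without common zero \cite[8.2.2, Lemma~2]{BGR}. A small perturbation makes the generators polynomials and does not change the $D_i$.
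\end{proof}

\begin{proposition}\label{prop:lift}
For a fine family there are a stage $Y'\to Y$, an integer $e'\ge1$ and functions $h_1,\dots,h_s\in\cO(Y')$ such that $\max_j|h_j|=\psi^{e'}$ on $\widehat Y$, and such that each subset $\{|h_i|=\max_j|h_j|\}$ of $Y'$ is affinoid.
\end{proposition}

\begin{proof}
Choose $\varepsilon<\min(1,\inf_D\psi)$. Apply Lemma~\ref{lem:approx} on each $V_i$ to the $g_j$ and the $z_l$, with a common stage and exponent $e$. We obtain functions $a_{ij},t_{il}\in\cO(V_i')$. By \eqref{eq:approx}, $z^{-1}(D_i)$ is the preimage of the rational domain
\[
Y_i'=\{|a_{ii}|\ge\varepsilon^e,\ |a_{ij}|\le|a_{ii}|,\ |t_{il}|\le1\text{ for all }j,l\}\subset V_i' .
\]
The reduced affinoids $Y_i'$ cover the stage $Y'$. Above $Y_i'$ we have
\begin{equation}\label{eq:close}
|a_{ii}|=\psi^e,\qquad|a_{ij}-(g_j^\sharp)^e|<\psi^e,\qquad|t_{il}-(z_l^\sharp)^e|<1 .
\end{equation}
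In particular, $Y_i'\cap Y_j'$ is the subset $\{|a_{ij}/a_{ii}|=1\}$ of $Y_i'$.

\emph{The formal model.} Since $C$ is algebraically closed, the rings $A_i=\cO(Y_i')^\circ$ are topologically of finite presentation over $\cO_C$, and $\bar A_i=A_i\otimes_{\cO_C}k$ is the canonical reduction of $Y_i'$. Their formation commutes with passage to the subsets $\{|a_{ij}/a_{ii}|=1\}$ \cite[6.4.3 and 7.2.6]{BGR}. Hence the $\operatorname{Spf}A_i$ glue to a flat formal model $\mathfrak Y$ of $Y'$. Let $\bar Y$ be its special fibre.

The modules $a_{ii}A_i$ glue to a line bundle $\cL$ on $\mathfrak Y$ whose generic fibre is $\cO_{Y'}$. By \eqref{eq:close}, the reductions of the $t_{il}$ glue to functions $\bar t_l$ on $\bar Y$. Likewise the reductions of the $a_{ij}$ glue to sections $\bar a_j$ which generate $\bar\cL=\cL|_{\bar Y}$. We obtain a morphism
\[
\phi=(\bar t,[\bar a_1:\dots:\bar a_s]):\bar Y\longrightarrow\A^n_k\times\mathbf P^{s-1}_k,\qquad\phi^*\cO(1)=\bar\cL,
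\]
for which the preimage of the $i$th standard chart is $\operatorname{Spec}\bar A_i$.

\emph{The morphism $\phi$ is finite.} We must show that $\bar A_i$ is integral over $B_i=k[\bar t_l,\bar a_j/\bar a_i]$. Let $\mathfrak p$ be a minimal prime of $\bar A_i$, and let $O$ be a valuation ring of its residue field containing the image of $B_i$. It suffices to show that $O$ contains $\bar A_i/\mathfrak p$.

Choose a rank-one point of $Y_i'$ reducing to $\mathfrak p$, and lift it to a geometric point $\Spa(\Omega,\cO_\Omega)\to\widehat Y$. Extend $O$ to a valuation ring of the residue field of $\Omega$, with preimage $\Omega^+\subset\cO_\Omega$. As $X$ is partially proper, the induced point of $X$ extends to $\Spa(\Omega,\Omega^+)$. The extension lands in $Y^+$ because $Y\subset\Int(Y^+)$, and it lifts compatibly through the finite \'etale stages to $\widehat Y^+$. By \eqref{eq:close} and the choice of $O$, the elements $z_l^\sharp$ and $(g_j/g_i)^\sharp$ lie in $\Omega^+$. The extended point therefore lies in $z^{-1}(D_i)$, and so above $Y_i'$. Thus $A_i$ maps into $\Omega^+$, as required.

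\emph{Lifting.} By Serre vanishing, $H^1(\bar Y,\bar\cL^{\,r})=0$ for some $r\ge1$. Choose a pseudouniformizer $\pi$ of $C$ dividing $p$, and a section $k\to\cO_C/\pi$. The field $k$ is the filtered colimit of the rings $\cO_C/\pi$ as $|\pi|\to1$. By finite presentation, after increasing $|\pi|$ we have
\[
(\mathfrak Y,\cL)\otimes_{\cO_C}\cO_C/\pi\simeq(\bar Y,\bar\cL)\otimes_k\cO_C/\pi ,
\]
compatibly with reduction to $k$. Hence $H^1(\mathfrak Y,\cL^r/\pi)=0$, and each $\bar a_j^{\,r}$ lifts modulo $\pi$. By flatness and this vanishing, it lifts successively modulo all powers of $\pi$. We get $h_j\in H^0(\mathfrak Y,\cL^r)\subset\cO(Y')$ with
\[
|h_j-(g_j^\sharp)^{er}|<\psi^{er}.
\]
It follows that $\max_j|h_j|=\psi^{er}$, and that $|h_i|$ attains this maximum exactly on $Y_i'$.
\end{proof}

\subsection{The Stein exhaustion}

\begin{proof}[Proof of Theorem~\ref{thm:descent}]
First, $X$ contains no proper rigid subspace of positive dimension. Indeed, a proper subspace lies in $Y=Y_{m+2}$ for some $m$. On each connected component of its reduced preimage in $Y'$, the functions $h_j$ of Proposition~\ref{prop:lift} are constant. The component therefore lies in an affinoid and is a point.

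Next fix $m$, and let $y$ be a Berkovich point of $Y_{m+2}\setminus Y_m$. We claim that
\begin{equation}\label{eq:separate}
|h(y)|>\sup\nolimits_{Y_m}|h|\quad\text{for some }h\in\cO(Y_{m+2}).
\end{equation}
Lift $y$ to $\hat y\in\widehat Y$. For some $l$, the function $w=\varpi^{-2}z_l$ satisfies $|w(\hat y)|>1$, whereas $|w|\le1$ above $Y_m$. If $(g_j)$ is fine, so is the enlarged family $(g_j,g_jw^i)_j$ for every $i\ge1$, since its rational covering refines $(D_j)$. Its maximum is $\psi\max(1,|w|)^i$. For large $i$, the value of this maximum at $\hat y$ exceeds its supremum above $Y_m$.

Proposition~\ref{prop:lift} now gives a function $h'$ on a stage $Y'$ whose absolute value at some point above $y$ exceeds its supremum above $Y_m$. Let $\sigma_1,\sigma_2,\ldots\in\cO(Y)$ be the elementary symmetric functions of the values of $h'$ on the fibres of $Y'\to Y$. At any point of $Y$, the largest absolute value of $h'$ on the fibre equals $\max_j|\sigma_j|^{1/j}$. So one of the $\sigma_j$ satisfies \eqref{eq:separate}.

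The set $Y_{m+2}\setminus\Int(Y_{m+1})$ is compact and disjoint from $Y_m$. After rescaling, \eqref{eq:separate} gives $h_1,\dots,h_q\in\cO(Y_{m+2})$ such that $\max_j|h_j|$ is greater than $1$ on this set and less than $1$ on $Y_m$. Put
\[
W_m=\{y\in Y_{m+2}:|h_j(y)|\le1\text{ for all }j\},\qquad\text{so that}\quad Y_m\subset W_m\subset\Int(Y_{m+1}).
\]
The map $(h_j)$ from $W_m$ to the closed unit polydisc is a base change of the boundaryless map $\Int(Y_{m+1})\to\A^q$, and its source is compact. It is therefore proper. Its classical fibres are finite by the first paragraph, so it is finite \cite[9.6.3]{BGR}. Thus $W_m$ is affinoid.

Finally, $W_m\subset\Int(W_{m+1})$ and $W_{m+1}\subset Y_{m+2}$. The $h_j$ are thus defined on $W_{m+1}$, and they exhibit $W_m$ as a Weierstrass domain in it.
\end{proof}

\section{Evaluation at many untilts}\label{sec:infinite}

For a vector bundle $\cW$ on $\cX$, let $\BC(\cW)$ be the diamond $S\mapsto H^0(\cX_S,\cW)$. It is separated over $\Spd C^\flat$. If all slopes of $\cW$ are negative, then $\BC(\cW)=0$, and $S\mapsto H^1(\cX_S,\cW)$ is a separated diamond \cite[Propositions~II.2.5 and~II.2.16]{FS}.

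\begin{proposition}\label{prop:embedding}
Let $K\subset G(E)$ be compact open. There is a closed immersion of $\Sht_\infty$ into a finite product of affine lines over untilts of $C^\flat$, with coordinates $f_j$, such that the subsets $\{\max_j|f_j|\le R\}$ are $K$-stable.
\end{proposition}

\begin{proof}
Choose a closed embedding $G\hookrightarrow\mathrm{SL}(V)$, so that $G$ is closed in $\operatorname{End}(V)$. Write $\cE_V$ for the vector bundle attached to $\cE_b$ and $V$, and put $\Sigma=\sum x_i$. The torsor $\cE_b$ is a closed subscheme of the total space of $V^\vee\otimes_E\cE_V$. The bounds $\mu_i$ limit the order of the poles of a trivialization by some integer $m$. We obtain an injection
\[
\Sht_\infty\hookrightarrow\BC(\cW),\qquad\cW=V^\vee\otimes_E\cE_V(m\Sigma).
\]

This injection is a closed immersion. The ideal of $G$ in $\operatorname{End}(V)$ is generated by a finite-dimensional subspace stable under left translation by $G$. So $G$ is the zero scheme of an equivariant polynomial map $\operatorname{End}(V)\to V'$, for some representation $V'$. Twisting by $\cE_b$ gives a morphism $\BC(\cW)\to\BC(\cE_{V'}(m'\Sigma))$ for large $m'$. Its zero fibre is closed because the target is separated. This fibre parametrizes the meromorphic trivializations of $\cE_b$ with poles of order at most $m$ in $V$. Inside it, boundedness by $\mu_i$ is a closed condition \cite[\S VI.2]{FS}.

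Now choose distinct closed points $y_1,\dots,y_q$ of $\cX$, so many that $\cW'=\cW(-\sum y_j)$ has only negative slopes. The sequence
\[
0\longrightarrow\BC(\cW)\longrightarrow\prod_j(\cW|_{y_j})^\diamond\longrightarrow H^1(\cX_{(-)},\cW')
\]
is exact, and its last term is separated. Hence evaluation at the $y_j$ is a closed immersion.

The fibre $\cW|_{y_j}=V^\vee\otimes_E\cE_V(m\Sigma)|_{y_j}$ is an affine space over the residue field of $y_j$, which is an untilt of $C^\flat$. Choose coordinates from a basis of a $K$-stable $\cO_E$-lattice in $V^\vee$ and any basis of the second factor. Then $K$ acts through invertible matrices over $\cO_E$ and preserves the maximum norm.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shtuka}]
The space $\widetilde X=X^\diamond\times_{\Sht_K}\Sht_\infty$ is a $K$-torsor over $X^\diamond$. Let $f$ be the composite of $\widetilde X\to\Sht_\infty$ with the closed immersion of Proposition~\ref{prop:embedding}. It is quasi-compact, and each of its fibres maps into a fibre of $|X|\to|\Sht_K|$. Theorem~\ref{thm:descent} applies.
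\end{proof}

Taking $X=M_{K,C}$ and using Lemma~\ref{lem:permanence}(a), we obtain Theorem~\ref{thm:main}(i).

\section{Stein period domains}\label{sec:period}

\subsection{Quasi-split conventions}
From now on we work over $C$, as Lemma~\ref{lem:permanence}(a) allows. Let $\infty\in\cX$ be the point defined by $C$, and let $t$ be a uniformizer of $B_{\mathrm{dR}}^+=\widehat\cO_{\cX,\infty}$.

Let $G^*$ be a quasi-split group with a Borel pair. Let $\cE$ be a $G^*$-bundle on $\cX$ with dominant Harder--Narasimhan type $\nu$, normalized so that $\cO(1)$ has type $1$. Let $\lambda$ be a dominant cocharacter, minuscule if $E$ is $p$-adic. Write $\cF^{\mathrm c}$ for the $G^*(B_{\mathrm{dR}}^+)$-orbit of $\lambda(t)$ in the affine Grassmannian, and $\cF$ for its closure. After trivializing $\cE$ at $\infty$, a point $x\in\cF$ defines a modification $\cE_x$. For $\mathbf G_m$ it has degree $\nu-\lambda$.

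Let $\cF^{\sst}$ be the open locus where $\cE_x$ is semistable, equivalently where $\ad\,\cE_x$ is semistable. Put $c_\alpha=\langle\omega_\alpha,\lambda-\nu\rangle$. We call $(G^*,\cE,\lambda)$ a \emph{period datum} if all $c_\alpha\ge0$ and $\cF^{\sst}\ne\emptyset$. The Kottwitz invariant of $\cE_x$ is independent of $x$, so all semistable $\cE_x$ come from one basic class $b_0$. Let $G$ be the inner form of $G^*$ defined by $b_0$. Rationality of $\alpha$ always refers to $G$.

Passing to the adjoint group changes $\cF$ and $\cF^{\sst}$ by a finite universal homeomorphism. For adjoint groups, the equivalence $\Bun_G\simeq\Bun_{G^*}$ of \cite[\S III.4]{FS} identifies $\cF^{\sst}$ with the admissible locus of a triple $(G,b,\mu)$, where $(\nu,\lambda)=(-w_0\nu_b,-w_0\mu)$. Every triple of Theorem~\ref{thm:main} with $G$ adjoint arises in this way. The opposition involution $-w_0$ preserves rationality. Hence, for adjoint groups, Theorem~\ref{thm:main}(ii) amounts to the following statement.

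\begin{theorem}\label{thm:period}
For a period datum, $\cF^{\sst}$ is Stein if and only if $c_\alpha=0$ for every rational $\alpha$.
\end{theorem}

\subsection{Hodge--Newton reduction}
Call a standard parabolic $P=LN$, or its Levi $L$, \emph{compatible} if $L$ contains the centralizer of $\nu$. Then $\cE$ has a reduction $\cE_L$ of type $\nu$, and $\cN=\cE_L\times^LN$ is a successive extension of vector bundles with positive slopes. Use a trivialization of $\cE_L$ at $\infty$, and let $\cF_L\subset\cF$ be the variety attached to $(L,\cE_L,\lambda)$. Write $2\rho_N$ for the sum of the roots in $N$.

We recall the geometry of semi-infinite orbits; see \cite[\S3]{MV07}, and \cite[\S2]{CFS21} for the minuscule case. By the Iwasawa decomposition, every geometric point $x\in\cF$ is an $N(B_{\mathrm{dR}})$-translate of a unique point $\operatorname{pr}(x)$ of the affine Grassmannian of $L$. The bundle $\cE_x$ inherits a reduction to $P$ with Levi quotient $\cE_{L,\operatorname{pr}(x)}$. If $\lambda'$ is the type of $\operatorname{pr}(x)$, then $\lambda-\lambda'$ is a sum of positive coroots.

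The locus $\cF^\circ$ where only coroots of $L$ occur in this sum is the open Bia{\l}ynicki-Birula stratum. The map $\operatorname{pr}:\cF^\circ\to\cF_L$ is an affine morphism of varieties, with the inclusion as a section. For $x_0\in\cF_L^{\mathrm c}(C)$, the orbit
\begin{equation}\label{eq:orbit}
A(x_0)=N(B_{\mathrm{dR}}^+)\,x_0\subset\cF^{\mathrm c}
\end{equation}
is an affine space of dimension $\langle2\rho_N,\lambda\rangle$.

The next lemma is a form of the Hodge--Newton decomposition; compare \cite{CFS21}.

\begin{lemma}\label{lem:HN}
Let $(G^*,\cE,\lambda)$ be a period datum with $c_\alpha=0$ and $\langle\alpha,\nu\rangle>0$. Let $P=LN$ be the maximal parabolic of type $\alpha$. Then $\cF^{\sst}$ is the preimage of $\cF_L^{\sst}$ in $\cF^\circ$, and one of these spaces is Stein if and only if the other is. Moreover, $(L,\cE_L,\lambda)$ is a period datum, and for $\beta\ne\alpha$ both the number $c_\beta$ and the rationality of $\beta$ are the same for the two data.
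\end{lemma}

\begin{proof}
The reduction to $P$ filters $\ad\,\cE_x$. The graded pieces are associated with $\cE_{L,\operatorname{pr}(x)}$ and the grading $\operatorname{Lie}G^*=\bigoplus\mathfrak g_j$ defined by $\alpha$. Each $\det\mathfrak g_j$ is a multiple of $\omega_\alpha$. The degree of the subbundle attached to $\operatorname{Lie}N$ is a positive multiple of
\[
\langle\omega_\alpha,\nu-\lambda'\rangle=\langle\omega_\alpha,\lambda-\lambda'\rangle\ge0 .
\]
If $\cE_x$ is semistable, this degree must vanish, so $x\in\cF^\circ$.

For $x\in\cF^\circ$ all graded pieces have degree zero. Thus $\ad\,\cE_x$ is semistable if and only if they all are. The piece $\mathfrak g_0$ is $\ad\,\cE_{L,\operatorname{pr}(x)}$. If it is semistable, the slope of $\cE_{L,\operatorname{pr}(x)}$ is central in $L$ and killed by $\omega_\alpha$. It is then central in $G^*$, and all pieces are semistable. This proves the description of $\cF^{\sst}$. The assertion on Steinness follows from Lemma~\ref{lem:permanence}(b) and (d).

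The weight $\omega_\beta$ for $L$ differs from that for $G^*$ by a multiple of $\omega_\alpha$, so $c_\beta$ is unchanged. We have also shown that $b_0$ can be represented by the basic element of $L(\breve E)$ attached to $\cF_L^{\sst}$. Twisting $P$ and $L$ by this element gives a parabolic of type $\alpha$ in $G$, whose Levi is the inner form attached to $(L,\cE_L,\lambda)$. Parabolics of this Levi correspond to parabolics of $G$ contained in the twist of $P$. This proves the assertion on rationality.
\end{proof}

\subsection{Transversal affine spaces}
Fix a prime $\ell\ne p$. Consider a morphism for which $Rf_!$ is defined in \cite{Sch17}: it is compactifiable, representable in locally spatial diamonds, and locally of finite geometric transcendence degree. We say that it has \emph{amplitude at most $a$} if every base change $f$ of it to a locally spatial diamond satisfies $R^if_!=0$ on \'etale $\Fl$-sheaves for $i>a$.

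Amplitudes add under composition. Open and closed immersions, pro-finite \'etale maps, and torsors under locally profinite groups have amplitude at most $0$. A cohomologically smooth map $f$ of pure dimension $d$ has amplitude at most $2d$, because the right adjoint $Rf^!$ carries $D^{\ge0}$ into $D^{\ge-2d}$.

Call a subvariety $A\simeq\A^n_C$ of $\cF$ \emph{transversal} if the map $A^\diamond\to\Bun_{G^*}\times\Spd C$, $x\mapsto\cE_x$, has amplitude at most $2n$ and has open image in $|\Bun_{G^*}|$. Every nonempty open subset of $|\Bun_{G^*}|$ contains a basic point \cite[proof of Corollary~IV.1.23]{FS}. Hence a transversal affine space meets the open set $\cF^{\sst}$, and so contains a $C$-point of it.

\begin{lemma}\label{lem:charts}
Let $(G^*,\cE,\lambda)$ be any triple as above.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\cE$ is semistable, then $\cF^{\mathrm c}$ is covered by transversal affine spaces.
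\item Let $P=LN$ be compatible, and let $x_0\in\cF_L^{\mathrm c}(C)$. Suppose that $\cE_{L,x_0}$ is semistable and that its slope pairs negatively with all roots in $N$. Then $A(x_0)$ is transversal.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The cell $\cF^{\mathrm c}$ is covered by open affine spaces of dimension $\langle2\rho,\lambda\rangle$. The group $\Aut(\cE)$ is locally profinite, and its classifying stack is open in $\Bun_{G^*}$ \cite[\S III.4]{FS}. Thus $[\Aut(\cE)\backslash\cF^{\mathrm c}]$ is open in the stack of modifications of exact type $\lambda$ at $\infty$. That stack is fibred over $\Bun_{G^*}\times\Spd C$ in open Schubert cells, which are cohomologically smooth of dimension $\langle2\rho,\lambda\rangle$ \cite[Proposition~VI.2.4]{FS}. Cohomologically smooth maps are open, so (a) follows.

(b) Let $\mathcal M$ be the stack over $\Spd C$ of $P$-bundles whose Levi quotient is geometrically isomorphic to $\cE_{L,x_0}$. By the hypothesis on the slope, this is the Fargues--Scholze chart at $\cE_{x_0}$. By \cite[Theorem~V.3.7]{FS}, the map $\mathcal M\to\Bun_{G^*}\times\Spd C$ is partially proper, representable in locally spatial diamonds, and cohomologically smooth of dimension $\langle2\rho_N,\lambda-\nu\rangle$.

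Choosing an isomorphism of the Levi quotient with $\cE_{L,x_0}$ gives a torsor $\widetilde{\mathcal M}\to\mathcal M$ under a locally profinite group. The space $\widetilde{\mathcal M}$ classifies torsors under $\cN'=\cE_{L,x_0}\times^LN$.

Since $\lambda$ is dominant, the identification away from $\infty$ extends to a homomorphism $\cN'\to\cN$. By Beauville--Laszlo gluing, an $\cN'$-torsor together with a trivialization of the induced $\cN$-torsor is the same as a point of
\[
\cN(B_{\mathrm{dR}}^+)/\cN'(B_{\mathrm{dR}}^+)=A(x_0).
\]
The slopes of $\cN$ are positive. Therefore $\cN$-torsors are trivial v-locally on the base, and $H^0(\cN)$ is a successive extension of positive Banach--Colmez spaces, cohomologically smooth of dimension $\langle2\rho_N,\nu\rangle$ \cite[\S\S II.2--II.3]{FS}. So $A(x_0)^\diamond\to\widetilde{\mathcal M}$ is a torsor under $H^0(\cN)$. The composite to $\Bun_{G^*}\times\Spd C$ has amplitude at most $2\langle2\rho_N,\lambda\rangle=2\dim A(x_0)$, and it has the same open image as $\mathcal M$.
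\end{proof}

\begin{lemma}\label{lem:exists}
Let $(G^*,\cE,\lambda)$ be a period datum with $\Delta\ne\emptyset$ and all $c_\alpha>0$. Then either $\cF^{\sst}$ contains a projective variety of positive dimension, or some transversal affine space is not contained in $\cF^{\sst}$.
\end{lemma}

\begin{proof}
Suppose that $\cE$ is semistable. Then $\lambda$ is noncentral, so $\cF^{\mathrm c}$ contains a flag variety of positive dimension. The assertion follows from Lemma~\ref{lem:charts}(a).

Otherwise, consider the compatible Levi subgroups $L\ne G^*$ for which $\cE_{L,x_0}$ is semistable for some $x_0\in\cF_L^{\mathrm c}(C)$. The centralizer of $\nu$ is one of them, by Lemma~\ref{lem:charts}(a) applied to that group. Choose a maximal such $L$, and let $\nu'$ be the slope of $\cE_{L,x_0}$.

For $\beta\notin\Delta_L$ we have $\langle\omega_\beta,\nu'\rangle=-c_\beta<0$. Hence $\nu'$ is not dominant, and $\langle\alpha,\nu'\rangle<0$ for some $\alpha\notin\Delta_L$. Let $L'$ be the standard Levi with simple roots $\Delta_L\cup\{\alpha\}$. Lemma~\ref{lem:charts}(b) applies to $L\subset L'$ and gives an affine space in $\cF_{L'}^{\mathrm c}$ through $x_0$ which is transversal for $L'$. It contains a $C$-point at which the $L'$-bundle is semistable. By maximality, $L'=G^*$. Since $\nu'$ is not central, $x_0\notin\cF^{\sst}$.
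\end{proof}

\subsection{Codimension two and Hartogs extension}
For a $G^*$-bundle $\cE'$ of dominant type $\nu'$, put $d(\cE')=\langle2\rho,\nu'\rangle$. This is the degree of the positive part of $\ad\,\cE'$, so it is a positive integer unless $\cE'$ is semistable.

\begin{lemma}\label{lem:codim}
Suppose that $G$ is adjoint, $E$-simple and isotropic. Then $d(\cE_x)\ge2$ for every geometric point $x$ of $\cF\setminus\cF^{\sst}$.
\end{lemma}

\begin{proof}
The bundle $\cE_x$ corresponds to a nonbasic class $b'\in B(G)$ with trivial Kottwitz invariant. Write the Iwahori--Weyl group of $G_{\breve E}$ as $W_a\rtimes\Omega$, using an alcove stable under the Frobenius $\sigma$. By \cite[Theorem~3.7]{He14}, in the form recalled in \cite[\S1]{HZ}, the class $b'$ has a $\sigma$-straight representative $w$. This means that $w\sigma(w)\cdots\sigma^{i-1}(w)$ has length $i\langle2\rho,\nu_{b'}\rangle=i\,d(\cE_x)$ for every $i\ge1$.

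Suppose that $d(\cE_x)=1$. The $\Omega$-component of $w$ has trivial image in $\Omega_\sigma$. After $\sigma$-conjugation by $\Omega$, we may therefore assume that $w$ is a simple reflection. By straightness, its $\sigma$-orbit generates an infinite group. The orbit thus contains a whole connected component of the affine Dynkin diagram. Since $G$ is $E$-simple, $\sigma$ permutes the components transitively, so it is transitive on all vertices. Then $\sigma$ fixes only one point of the alcove, and $G$ has $E$-rank zero. This is a contradiction.
\end{proof}

\begin{proposition}\label{prop:notstein}
If $G$ is adjoint, $E$-simple and isotropic, and all $c_\alpha>0$, then $\cF^{\sst}$ is not Stein.
\end{proposition}

\begin{proof}
Suppose that it is Stein. By Lemma~\ref{lem:exists}, there is a transversal $A\simeq\A^n_C$ not contained in $\cF^{\sst}$. After rescaling, the closed unit polydisc $D\subset A$ has nonempty nonsemistable locus $Z$. This locus is closed and stable under generization.

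Let $\operatorname{sp}:D\to\A^n_k$ be the specialization map, and let $\bar Z$ be the closure of $\operatorname{sp}(Z)$. Since $\operatorname{sp}(Z)$ is pro-constructible, it contains every generic point $\xi$ of $\bar Z$. Passing to a generization, we write $\xi=\operatorname{sp}(z)$ with $z\in Z$ of rank one. If $\xi$ has dimension $s$, then $s$ of the coordinates have algebraically independent reductions at $z$. Proposition~\ref{prop:dim} and Lemma~\ref{lem:codim} give
\[
s\le n-d(\cE_z)\le n-2 .
\]

Thus $\bar Z$ has codimension at least two. Put $W=\operatorname{sp}^{-1}(\A^n_k\setminus\bar Z)$, a nonempty quasi-compact open subset of $D\cap\cF^{\sst}$. Choose a pseudouniformizer $\pi$ such that $\cO_C/\pi$ is a $k$-algebra. The regular functions on $\A^n_k\setminus\bar Z$ are the polynomials, and the same holds after extending scalars to $\cO_C/\pi$. Successive approximation modulo powers of $\pi$ gives $\cO(W)=\cO(D)$.

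By Steinness, $W$ maps into an affinoid open $U\subset\cF^{\sst}$. The homomorphism $\cO(U)\to\cO(W)=\cO(D)$ extends this map to $D\to U$. The composite $D\to U\subset\cF$ agrees with the inclusion on $W$. As $D$ is integral and $\cF$ is separated, the two maps agree everywhere. Hence $D\subset\cF^{\sst}$, contradicting $Z\ne\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:period}]
We use induction on $|\Delta|$. By Lemma~\ref{lem:permanence}, we may assume that $G^*$ is adjoint and $E$-simple. If $\lambda=0$, then $\nu=0$, all $c_\alpha$ vanish, and $\cF$ is a point. So assume $\lambda\ne0$.

Suppose that all $c_\alpha>0$. If $G$ is anisotropic, no $\alpha$ is rational and $G(E)$ is compact, so $\cF^{\sst}=M_{G(E)}$ is Stein by Theorem~\ref{thm:shtuka}. If $G$ is isotropic, some $\alpha$ is rational, and $\cF^{\sst}$ is not Stein by Proposition~\ref{prop:notstein}.

Suppose instead that some $c_\alpha$ vanishes. We have $\nu=\lambda^\diamond-\sum_\beta c_\beta\beta^\vee$, where $\lambda^\diamond$ is the Galois average of $\lambda$ and $\beta^\vee$ is the average of the coroots in the orbit $\beta$. If all $c_\beta$ vanish, choose $\alpha$ with $\langle\alpha,\lambda^\diamond\rangle>0$. If not, the connectedness of the Dynkin diagram modulo Galois lets us choose $\alpha$ with $c_\alpha=0$ adjacent to some $\beta$ with $c_\beta>0$. In both cases $c_\alpha=0$ and $\langle\alpha,\nu\rangle>0$. Lemma~\ref{lem:HN} and the induction hypothesis finish the proof.
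\end{proof}

\section{Arbitrary open levels}\label{sec:levels}

We return to the notation of the introduction. Write $G^{\ad}=\prod_iG_i$ with $G_i$ simple over $E$, and let $I$ be the set of $i$ for which $H$ has unbounded image in $G_i(E)$.

We use three facts about an isotropic $G_i$. The group $G_i^{\mathrm{sc}}(E)$ is generated by the unipotent radicals of its parabolic subgroups, and its image in $G_i(E)$ is closed, normal and cocompact \cite[Theorem~I.2.3.1]{Mar91}. Every proper open subgroup of $G_i^{\mathrm{sc}}(E)$ is bounded, by a theorem of Tits \cite{Pra82}.

\begin{lemma}\label{lem:open}
For $i\in I$, the group $H$ contains the image of $G_i^{\mathrm{sc}}(E)$.
\end{lemma}

\begin{proof}
The group $G_i$ is isotropic, since $G_i(E)$ is unbounded. The preimage $H_i$ of $H$ in $G_i^{\mathrm{sc}}(E)$ is open and normalized by $H$. Suppose that it is a proper subgroup. It is then bounded, so it has a nonempty convex set of fixed points in the building of $G_i$. This set is bounded: otherwise it would contain a ray, and the Zariski dense group $H_i$ would lie in a proper parabolic subgroup. Since $H$ preserves this set, it has bounded image in $G_i(E)$, a contradiction.
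\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $i\notin I$, choose a compact open $K_i\subset G_i(E)$ containing the image of $H$. Let $H^{\mathrm{ab}}\subset G^{\mathrm{ab}}(E)$ be generated by the image of $H$ and the maximal compact subgroup. Consider the open subgroup
\[
\Lambda_0=\prod_{i\in I}G_i(E)\times\prod_{i\notin I}K_i\times H^{\mathrm{ab}}\quad\text{of}\quad\Lambda=G^{\ad}(E)\times G^{\mathrm{ab}}(E).
\]
By Lemma~\ref{lem:open}, the image of $H$ is cocompact in $\Lambda_0$. The map $G(E)\to\Lambda$ is proper, so $H$ has finite index in the preimage of $\Lambda_0$. Every conjugate of $\Lambda_0$ in $\Lambda$ is commensurable with $\Lambda_0$. Hence all stabilizers of $G(E)$ on the countable set $\Lambda/\Lambda_0$ are commensurable with $H$.

It follows that $M'=M_\infty\times^{G(E)}(\Lambda/\Lambda_0)$ is a countable disjoint union of spaces $M_{H'}$ with $H'$ commensurable with $H$. By Lemma~\ref{lem:permanence}(b) and (c), $M'$ is Stein if and only if $M_H$ is.

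On the other hand, pushing out $M_\infty$ to $\Lambda$ gives the torsor attached to $G^{\ad}\times G^{\mathrm{ab}}$. Since $b\in B(G,\mu)$, a modification is trivial exactly when it is semistable, and this can be tested on $G^{\ad}$. The period domain of the torus $G^{\mathrm{ab}}$ is a point. Thus over $C$, and up to a finite universal homeomorphism,
\[
M'\simeq\prod_{i\in I}\cF_i^a\times\prod_{i\notin I}M_{i,K_i}\times G^{\mathrm{ab}}(E)/H^{\mathrm{ab}},
\]
where $\cF_i^a$ and $M_{i,K_i}$ belong to the datum induced on $G_i$. All factors are nonempty, the last is countable and discrete, and the $M_{i,K_i}$ are Stein by Theorem~\ref{thm:shtuka}. Therefore $M_H$ is Stein if and only if $\cF_i^a$ is Stein for every $i\in I$. By Theorem~\ref{thm:period}, this holds exactly when $c_\alpha=0$ for every rational $\alpha$ belonging to a factor $G_i$ with $i\in I$.
\end{proof}

\appendix
\section{Amplitude and residual transcendence degree}\label{app:dim}

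The charts of $\Bun_{G^*}$ come with a cohomological dimension, while Proposition~\ref{prop:notstein} needs the dimension of a reduction. The following estimate links the two.

\begin{proposition}\label{prop:dim}
Let $(\A^n_C)^\diamond\to\Bun_{G^*}\times\Spd C$ be a morphism over $\Spd C$ of amplitude at most $2n$. Let $z$ be a rank-one point of the closed unit polydisc at which the coordinates $T_1,\dots,T_s$ have algebraically independent reductions over $k$. Then the bundle $\cE_z$ at $z$ satisfies $s+d(\cE_z)\le n$.
\end{proposition}

\begin{proof}
For a complete valued extension $F/C$, write $[F]=\Spd(F,\cO_C+\mathfrak m_F)$. Let $\Omega$ be a completed algebraic closure of the completed residue field $\mathcal H(z)$. The closure of $z$ in $\A^n_C$ is $[\mathcal H(z)]$, and $[\Omega]$ is pro-finite \'etale over it. So $[\Omega]\to\Bun_{G^*}\times\Spd C$ also has amplitude at most $2n$.

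Choose a bundle $\cE'$ on $\cX$ which becomes isomorphic to $\cE_z$ over $\Omega$. Bundles on the relative curve do not depend on the ring of integral elements. Base change along the point $\cE'$ therefore gives the map $[\Omega]\times\Aut(\cE')\to\Spd C$. By \cite[Proposition~III.5.1]{FS}, $\Aut(\cE')$ has a closed subgroup $U$ which is a successive extension of positive Banach--Colmez spaces, cohomologically smooth of dimension $d=d(\cE_z)$. Thus
\begin{equation}\label{eq:amp}
[\Omega]\times U\longrightarrow\Spd C\quad\text{has amplitude at most }2n.
\end{equation}

We next find cohomology in degree $2s$ on a base change of $[\Omega]$. The map $(T_1,\dots,T_s)$ sends $z$ to the Gauss point of $\A^s_C$. Let $F$ be the completed residue field of that point. Let $F^{\mathrm{ur}}\subset C'\subset\Omega$ be the completions of its maximal unramified extension and of its algebraic closure, and consider
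\[
q:[\Omega]\xrightarrow{\ u\ }[C']\xrightarrow{\ v\ }[F^{\mathrm{ur}}].
\]
The \'etale topoi of $[\Omega]$ and $[C']$ are those of their underlying spaces. These spaces are irreducible and $u$ preserves the generic point, so $Ru_*\Fl=\Fl$. The value group of $F$ is divisible, so $v$ is a torsor under a pro-$p$ group. By averaging, $\Fl$ is a direct summand of $Rq_*\Fl$. Since $q$ is proper, this remains true after any base change.

Let $V\subset\A^s_{C'}$ be the open unit polydisc centred at the tautological point $(T_1,\dots,T_s)\in C'^s$. All its rank-one points lie over the Gauss point of $\A^s_C$. Hence $V^\diamond$ is open in $[F]\times_{\Spd C}\Spd C'$. The ring $\cO_F$ maps to the ring $\cO_{C'}[[X_1,\dots,X_s]]$ of functions on $V$ bounded by $1$, which is strictly henselian. So the map $V^\diamond\to[F]$ lifts to $[F^{\mathrm{ur}}]$. Then
\[
\widetilde V=V^\diamond\times_{[F^{\mathrm{ur}}]}[\Omega]
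\]
is locally closed in $[\Omega]\times_{\Spd C}\Spd C'$, and $H_c^{2s}(\widetilde V,\Fl)$ contains $H_c^{2s}(V,\Fl)\ne0$ as a direct summand.

Finally, write the dualizing complex of $U_{C'}$ as $\mathcal G[2d]$, with $\mathcal G$ an invertible sheaf. By duality, $H_c^{2d}(U_{C'},\mathcal G)\ne0$. The K\"unneth formula gives
\[
H_c^{2s+2d}(\widetilde V\times U_{C'},\Fl\boxtimes\mathcal G)\ne0 .
\]
Comparing with \eqref{eq:amp}, we obtain $s+d\le n$.
\end{proof}

\begin{thebibliography}{HanSC}

\bibitem[BGR]{BGR} S.~Bosch, U.~G\"untzer and R.~Remmert, \emph{Non-Archimedean analysis}, Grundlehren Math. Wiss. 261, Springer, 1984.

\bibitem[CFS21]{CFS21} M.~Chen, L.~Fargues and X.~Shen, \emph{On the structure of some $p$-adic period domains}, Camb. J. Math. 9 (2021), 213--267.

\bibitem[FS]{FS} L.~Fargues and P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, Ast\'erisque 466 (2026).

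\bibitem[HanSC]{HanSC} D.~Hansen, \emph{On the supercuspidal cohomology of basic local Shimura varieties}, to appear.

\bibitem[HV]{HV} U.~Hartl and E.~Viehmann, \emph{The generic fiber of moduli spaces of bounded local $G$-shtukas}, arXiv:1712.07936.

\bibitem[He14]{He14} X.~He, \emph{Geometric and homological properties of affine Deligne--Lusztig varieties}, Ann. of Math. 179 (2014), 367--404.

\bibitem[HZ]{HZ} X.~He and R.~Zhou, \emph{On the connected components of affine Deligne--Lusztig varieties}, Duke Math. J. 169 (2020); arXiv:1610.06879.

\bibitem[HK]{HK} S.~Howe and C.~Klevdal, \emph{Admissible pairs and $p$-adic Hodge structures II: the bi-analytic Ax--Lindemann theorem}, arXiv:2308.11064.

\bibitem[MP21]{MP21} M.~Maculan and J.~Poineau, \emph{Notions of Stein spaces in non-Archimedean geometry}, J. Algebraic Geom. 30 (2021), 287--330; numbering as in arXiv:1711.04008.

\bibitem[Mar91]{Mar91} G.~A.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

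\bibitem[MV07]{MV07} I.~Mirkovi\'c and K.~Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. 166 (2007), 95--143.

\bibitem[Pra82]{Pra82} G.~Prasad, \emph{Elementary proof of a theorem of Bruhat--Tits--Rousseau and of a theorem of Tits}, Bull. Soc. Math. France 110 (1982), 197--202.

\bibitem[Sch15]{Sch15} P.~Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015), 945--1066.

\bibitem[Sch17]{Sch17} P.~Scholze, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343.

\bibitem[SW13]{SW13} P.~Scholze and J.~Weinstein, \emph{Moduli of $p$-divisible groups}, Camb. J. Math. 1 (2013), 145--237.

\bibitem[SW20]{SW20} P.~Scholze and J.~Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Stud. 207, Princeton University Press, 2020.

\bibitem[Yan26]{Yan26} J.~Yang, \emph{Steinness of the basic $\mathrm{GL}_n$ local Shimura tower in odd rank}, arXiv:2609.22921.

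\end{thebibliography}

\end{document}
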